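\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cA}{{\cal A}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Proof}{\medskip\noindent{\bf Proof:}\ \ }
\newcommand{\Proofof}[1]{\medskip\noindent{\bf Proof of #1:}\ \ }
\newcommand{\qed}{\leavevmode\unskip\penalty9999
                  \hbox{}\nobreak\hfill$\square$\goodbreak\medskip}

\begin{document}
\title{The tail distribution of a sum\\ of independent random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find an approximate formula for the tail distribution of the norm of a sum of independent random vectors. It has universal constants, it is valid at every level and in every separable Banach space, and it assumes nothing about the laws of the summands. The formula is the best bound that can be had by combining Bernstein's inequality for real sums with the first moment method. We deduce formulae for the $L_p$ and rearrangement invariant norms, a one sided version for convex sets, and a criterion for the strong law of large numbers.
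\\
\\
Keywords: sum of independent random vectors, tail distributions, decreasing rearrangement, majorizing measures, small covers, convex order.
\\
\\
A.M.S.\ Classification (2020): Primary 60G50, 60E15, 60B11; Secondary 46B09, 46E30.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_N$ be independent random vectors in a Banach space, and let $S$ be their sum. Hitczenko and Montgomery-Smith (2001) looked for a function of $t$, built from the laws of the separate summands, that agrees with $\Pr(|S|>t)$ up to a constant factor and a constant dilation of $t$. They found one for real summands with the strong L\'evy property. For vector valued summands they expressed various norms of the maximal partial sum through its tail, but the tail itself was left undetermined. Our purpose is to determine it.

The answer is made from two elementary estimates. If the real functions $h_n$ satisfy $|h_n|\le1$ and $\E h_n(X_n)=0$, and if the $B_n$ are Borel sets, then
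$$ \E\prod_n e^{h_n(X_n)}\le\prod_n e^{2\E h_n(X_n)^2},
\qquad
\E\prod_{n\in\Lambda}1_{B_n}(X_n)\le\prod_{n\in\Lambda}2\Pr(X_n\in B_n). $$
Call the product under each expectation on the left a {\em witness}, and the number on the right its {\em price}. Let $f(t)$ be the least total price of a positive combination of witnesses that is at least $1$ wherever $|x_1+\dots+x_N|>t$. Markov's inequality bounds the tail by $f$. We prove that this bound is always correct: for a universal constant $c$,
$$ c^{-1}f(ct)\le\Pr(|S|>t)\le f(t)\qquad(t>0). $$

The factor $2$ in the prices is what gives the statement its content. Without it, one could use the atoms of the probability space as witnesses. With it, an atom costs $2^N$ times its probability. Any larger constant would serve equally well. The formula is variational, and this is to be expected, since already for Rademacher sums it contains a form of the theorem of Bednorz and Lata{\l}a (2014).

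We turn to earlier work. On the real line, Hahn and Klass (1997) treated identically distributed summands, and Lata{\l}a (1997) found the moments of positive and of symmetric sums. The tail formula of Hitczenko and Montgomery-Smith followed, and Klass and Nowicki (2010) obtained quantile bounds for arbitrary real summands. In these tail estimates one discards the large values of the summands and applies an exponential bound to what is left. This is a cover by a few witnesses, much like those above.

In a Banach space even the size of $\E|S|$ is a deep matter. Talagrand (1987) found it for Gaussian sums, and Bednorz and Lata{\l}a (2014) for Rademacher sums. Liu and Zadik (2026) gave an information theoretic proof of the latter result, and Hu, Wang and Wu (2026) extended it to coefficients with logarithmically concave tails. For heavier tails, Hu and Wang (2026) showed that the analogous description by convex hulls of linear functionals fails.

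For general symmetric summands there is the decomposition theorem of Bednorz and Martynek (2022) and Talagrand (2021). It splits the process into a part controlled by chaining and a part in which there is no cancellation. Positive processes were described by means of small covers by Park and Pham (2024), following a program of Talagrand (2010), and then by Bednorz, Martynek and Meller (2024). These are the results closest to ours. Taken together they describe the typical size of a symmetric sum in two stages. What we add is a single formula for the whole upper tail, with no hypothesis on the summands, and a version in which the norm need not be symmetric.

The plan of the proof is as follows. If an event is expensive to cover, then linear programming gives a measure on it that no witness can detect. We mix this measure into the law of $(X_n)$, and obtain a dependent sequence that satisfies both elementary estimates, with a larger constant. We then show that the sum of any such sequence is dominated by the independent sum in the convex order. This way of stating a comparison is modelled on van Handel's (2025) theorem for subgaussian vectors. Our two main tools are the Cauchy channel of Liu and Zadik and a kernel due to Li (2026). We prove what we need from both.

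Section~\ref{Defins} fixes notation. Section~\ref{Minor} proves a lower bound of majorizing measure type for sums that need not be symmetric, and Section~\ref{Split} uses it to split a linear functional into two parts. The part without cancellation is the subject of Section~\ref{Pos}. The comparison principle is in Section~\ref{Comp}, the tail formula in Section~\ref{Tail}, and its consequences in Section~\ref{Lp}.

\section{Notation and definitions}
\label{Defins}

The letter $c$ denotes a positive constant, which may change from line to line. It is universal unless we say otherwise. A prime on a random variable denotes a copy that is independent of everything else. We write $Z^*(\theta)=\inf\{t\ge0:\Pr(|Z|>t)\le\theta\}$ for the decreasing rearrangement, and
\begin{equation}\label{shortfall}
Z^{**}(\theta)=\frac1\theta\int_0^\theta Z^*(u)\,du=\min_{u\ge0}\Bigl\{u+\frac1\theta\,\E(|Z|-u)_+\Bigr\}.
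\end{equation}

Let $X=(X_1,\dots,X_N)$ have independent coordinates, where $X_n$ has law $P_n$ on $\Omega_n$. Put $\Omega=\prod_n\Omega_n$ and $P=\bigotimes_nP_n$. An {\em array\/} is a sequence $a=(a_n)$ of measurable functions $a_n:\Omega_n\to\R$. It is {\em centred\/} if $\E a_n(X_n)=0$ for every $n$. We put
$$ a(x)=\sum_na_n(x_n),\qquad \|a\|_1=\sum_n\int|a_n|\,dP_n,\qquad \sigma^2(a)=\sum_n\int a_n^2\,dP_n, $$
and $\|a\|_\infty=\max_n\sup|a_n|$.

Fix a number $A\ge1$; in the introduction it was $2$. A {\em witness\/} is a function on $\Omega$ of one of the following two kinds.
\begin{enumerate}
\item $w(x)=e^{h(x)}$, where $h$ is a centred array with $\|h\|_\infty\le1$. Its price is $e^{A\sigma^2(h)}$.
\item $w(x)=\prod_{n\in\Lambda}1_{B_n}(x_n)$, where $\Lambda\subseteq\{1,\dots,N\}$. Its price is $\prod_{n\in\Lambda}AP_n(B_n)$. We call this a {\em box}.
\end{enumerate}
For $E\subseteq\Omega$ define
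$$ \price(E)=\inf\Bigl\{\sum_j\alpha_j\price(w_j):\ \alpha_j\ge0,\ \sum_j\alpha_jw_j\ge1_E\Bigr\}, $$
where the infimum is over finite families of witnesses. This set function is increasing and subadditive. Since $e^u\le1+u+u^2$ for $|u|\le1$, every witness has $\E w(X)\le\price(w)$. The constant $1$ is a witness of price $1$. Hence
\begin{equation}\label{markov}
\Pr(X\in E)\le\price(E)\le1 .
\end{equation}

In Sections~\ref{Minor} to~\ref{Comp} we work in the {\em finite model}: each $\Omega_n$ is finite, and each of its points has positive mass. A {\em random array\/} always takes finitely many values. For a random array $\xi$ we set
$$ W(\xi)=\max\ \E\bigl(\xi(X)-\xi(X')\bigr), $$
where the maximum is over all couplings of $\xi$ with $X$.

Let $Y$ be a random point of $\Omega$, whose coordinates may be dependent, and let $K\ge1$. We say that $Y$ is {\em $K$-Bernstein\/} if
$$ \E\exp\bigl(h(Y)-\E h(Y)\bigr)\le e^{K\sigma^2(h)} $$
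for all centred arrays $h$ with $\|h\|_\infty\le1$. We say that $Y$ is {\em $K$-spread\/} if, for all $\Lambda$ and $y$,
$$ \Pr(Y_n=y_n\text{ for }n\in\Lambda)\le\prod_{n\in\Lambda}KP_n(y_n). $$
The sequence $X$ has both properties with $K=1$.

We use two standard dualities. The first is that of the transportation problem. If $G$ and $Z$ take finitely many values and $g$ is a real function, then there is a function $\gamma$ on the range of $G$ such that
\begin{equation}\label{transport}
\E\gamma(G)=0,\qquad \max_{\text{couplings}}\E g(G,Z)=\E\max_a\bigl(g(a,Z)-\gamma(a)\bigr).
\end{equation}
The second concerns the relative entropy $H(\nu|\mu)$:
\begin{equation}\label{gibbs}
\int g\,d\nu\le H(\nu|\mu)+\log\int e^g\,d\mu,
\end{equation}
with equality when $d\nu$ is proportional to $e^g\,d\mu$. Mutual information is denoted by $I(\,\cdot\,;\,\cdot\,)$.

\section{A minoration without symmetry}
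\label{Minor}

Let $\kappa(u)=\min\{1,u^2\}$. For an array $a$ and $s>0$ put
$$ \tilde a_n(x,x')=a_n(x)-a_n(x'),\qquad \varphi_s(a)=\sum_n\E\,\kappa\bigl(\tilde a_n(X_n,X_n')/s\bigr). $$
If $\xi$ is a random array with law $\mu$, define the decreasing function
$$ J(s)=-\int\log\Bigl(\int e^{-\varphi_s(a-b)/2}\,\mu(db)\Bigr)\mu(da). $$

\begin{thm}
\label{minor}
For every random array $\xi$ we have $\int_0^\infty J(s)\,ds\le c\,W(\xi)$.
\end{thm}

The left side does not change when $\xi$ is replaced by $-\xi$, whereas the right side may change by any factor. So the theorem cannot be obtained from the usual symmetrization inequality.

We start with random signs. This case is due to Liu and Zadik (2026), and the proof below is a shortened form of their method. Let $\varepsilon$ be uniform on $\{-1,1\}^N$.

\begin{lemma}
\label{signs}
Let $\tau$ be a random vector in $\R^N$ with finitely supported law $\mu$, and let $\beta$ be the maximum of $\E\langle\tau,\varepsilon\rangle$ over all couplings. Put
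$$ J_\tau(s)=-\int\log\Bigl(\int\exp\Bigl(-\sum_n\kappa\bigl((a_n-b_n)/s\bigr)\Bigr)\mu(db)\Bigr)\mu(da). $$
Then $\int_0^\infty J_\tau(s)\,ds\le39\pi\beta$.
\end{lemma}

\Proof Take $\gamma$ from (\ref{transport}) for $g(a,\varepsilon)=\langle a,\varepsilon\rangle$. Let $\zeta$ have independent standard Cauchy coordinates, independent of $\tau$, and put $Z_s=\tau+s\zeta$. Consider
$$ \Psi(s)=\max_a\Bigl(\sum_n\bigl(s|\zeta_n|-|Z_{s,n}-a_n|\bigr)-\gamma(a)\Bigr), $$
where $a$ runs over the range of $\tau$. This is bounded, and it is piecewise linear in $s$. Taking $a=\tau$ shows that $\E\Psi(s)\ge0$. As $s\to\infty$, it tends to $\max_a(\langle a-\tau,\sgn\zeta\rangle-\gamma(a))$, whose mean is $\beta$.

Let $\hat a$ be the first maximizer in some fixed order. For given $s$ it is a function of $Z_s$ alone. For almost every $s$,
$$ \frac{d\Psi}{ds}=2\sum_n|\zeta_n|\,1\{\sgn(Z_{s,n}-\hat a_n)\ne\sgn\zeta_n\}. $$
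Write $2\rho(s)$ for the mean of the right side. Then $\int_0^\infty\rho\le\beta/2$.

Fix $s$ and $n$, and let $o=(Z_{s,m})_{m\ne n}$ denote the other observations. Let $\delta_o(z)$ be the value of $\sgn(Z_{s,n}-\hat a_n)$ when $Z_{s,n}=z$. Since $\zeta_n$ is independent of $(\tau,o)$, the $n$th term of $\rho(s)$ is $\E\ell_o(\tau_n)$, where
$$ \ell_o(x)=\int q\Bigl(\frac{z-x}s\Bigr)1\{\delta_o(z)\ne\sgn(z-x)\}\,\frac{dz}s,\qquad q(u)=\frac{|u|}{\pi(1+u^2)}. $$
Let $y<x$ and $d=(x-y)/s$. Every $z$ in $(y,x)$ contributes to $\ell_o(x)$ or to $\ell_o(y)$. Hence
$$ \ell_o(x)+\ell_o(y)\ge\int_{d/3}^{2d/3}\min\{q(u),q(d-u)\}\,du\ge\frac{d^2}{\pi(9+4d^2)}\ge\frac{\kappa(d)}{13\pi}. $$

Now let $\tau^s$ be a conditionally independent copy of $\tau$ given $Z_s$. If $v\ge s$, we may realize $Z_v$ as $Z_s$ plus independent Cauchy noise, and then $(\tau^s,Z_v)$ has the same law as $(\tau,Z_v)$. The last display, applied at the scale $v$, therefore gives
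\begin{equation}\label{risk}
\E\sum_n\kappa\bigl((\tau_n-\tau^s_n)/v\bigr)\le26\pi\rho(v)\qquad(v\ge s).
\end{equation}

Next we estimate $i(s)=I(\tau;Z_s)$. The Poisson formula gives $\E\log(1+(\zeta_1-d)^2)=\log(4+d^2)$. So the relative entropy of two Cauchy laws of scale $s$, whose centres differ by $d$, is
$$ \log\Bigl(1+\frac{d^2}{4s^2}\Bigr)=2\int_{2s}^\infty\frac{d^2}{v^2+d^2}\,\frac{dv}v\le2\int_{2s}^\infty\kappa(d/v)\,\frac{dv}v . $$
Let $Z_s^\circ$ be a version of $Z_s$ made with fresh noise. By the chain rule, the convexity of relative entropy in its second argument, and (\ref{risk}),
$$ i(s)-i(2s)\le I(\tau;Z_s^\circ\mid Z_{2s})\le\E\sum_n\log\Bigl(1+\frac{(\tau_n-\tau_n^{2s})^2}{4s^2}\Bigr)\le52\pi\int_{2s}^\infty\rho(v)\,\frac{dv}v . $$
The function $i$ is bounded, and the same convexity shows that it is $O(s^{-2})$ at infinity. We may thus integrate in $s$, and we get $\int i\le52\pi\int\rho$. Finally, by (\ref{gibbs}) and (\ref{risk}),
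$$ J_\tau(s)\le I(\tau;\tau^s)+26\pi\rho(s)\le i(s)+26\pi\rho(s), $$
and so $\int J_\tau\le78\pi\int\rho\le39\pi\beta$. \qed

\Proofof{Theorem~\ref{minor}} Let $X^+$ and $X^-$ be copies of $X$, independent of each other and of $\xi$. Put $\tau_n=\tilde\xi_n(X_n^+,X_n^-)$. Conditionally on $X^\pm$, couple uniform signs $\varepsilon$ with $\tau$ in the optimal way, and call the resulting value $\beta(X^\pm)$. The signs are independent of $X^\pm$, so $X_n=X_n^{\varepsilon_n}$ defines a sequence with law $P$. Also
$$ \xi(X)=\tfrac12\bigl(\xi(X^+)+\xi(X^-)\bigr)+\tfrac12\langle\tau,\varepsilon\rangle . $$
Because $\xi$ is independent of $X^\pm$, the first term has the same mean as $\xi(X')$. Hence $\E\beta(X^\pm)\le2W(\xi)$.

We now apply Lemma~\ref{signs} conditionally on $X^\pm$, and remove the randomness of the distance in the manner of Talagrand (2021, Chapter 11). Since $e^{-u}\le1-u/2$ on $[0,1]$, independence gives, for every array $a$,
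$$ \E\exp\Bigl(-\sum_n\kappa\bigl(\tilde a_n(X_n^+,X_n^-)/s\bigr)\Bigr)\le e^{-\varphi_s(a)/2}. $$
By Jensen's inequality, the mean of $J_\tau(s)$ over $X^\pm$ is therefore at least $J(s)$. So $\int J\le78\pi W(\xi)$. \qed

\section{Splitting a random array}
\label{Split}

The next result is a one sided decomposition theorem, for an index with a prescribed law. Stopping a chain at its first large increment is a standard device; see Talagrand (2021, Chapter 9). We apply it to functions of two variables, so that the truncated increments are automatically centred.

\begin{thm}
\label{split}
Let $\xi$ be a centred random array, and let $\lambda>W(\xi)$. Then $\xi=\E\xi+\eta+r$, where the arrays $\eta$ and $r$ are functions of $\xi$ with the following properties.
\begin{enumerate}
\item $\E\|r\|_1\le c\lambda$.
\item If $Y$ is $K$-Bernstein, then $|\E(\eta(Y)-\eta(Y'))|\le cK\lambda$ for every coupling of $Y$ with $\xi$.
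\item $W(r)\le c\lambda$.
\end{enumerate}
\end{thm}

\Proof Let $\mu$ be the law of $\xi$, let $s_j=2^j$, and let $m$ be a large integer. Choose arrays $\xi^j$, for $-m\le j\le m$, that are conditionally independent given $\xi$. For $j<m$, the conditional law of $\xi^j$ is proportional to $e^{-\varphi_{s_j}(\xi-b)/2}\mu(db)$. For $j=m$ it is $\mu$. Let $H_j$ be the mean relative entropy of this conditional law with respect to $\mu$, and let $d_j=\E\varphi_{s_j}(\xi-\xi^j)$.

By the case of equality in (\ref{gibbs}), $H_j+d_j/2=J(s_j)$ for $j<m$. Also $H_m=0$ and $d_m=O(s_m^{-2})$. Since $\sum_js_jJ(s_j)\le2\int J$, Theorem~\ref{minor} shows that for large $m$
\begin{equation}\label{budget}
Ns_{-m}+\sum_js_j(H_j+d_j)\le c\lambda .
\end{equation}

The following quantities are functions of $(n,x,x')$:
$$ e_j=|\tilde\xi-\tilde\xi^j|,\qquad \Delta_j=\tilde\xi^j-\tilde\xi^{j+1},\qquad \chi_j=1\{|\Delta_k|\le3s_k\text{ for }j\le k<m\}. $$
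We take $m$ so large that $e_m\le s_m$ always. If $l$ is the least index with $\chi_l=1$, then
\begin{equation}\label{chain}
\tilde\xi=\tilde\xi^m+\sum_{j<m}\Delta_j\chi_j+R,\qquad R=\tilde\xi-\tilde\xi^l .
\end{equation}
Let $k$ be the largest index with $e_k>s_k$, or $k=-m-1$ if there is none. For $j>k$ we have $|\Delta_j|\le e_j+e_{j+1}\le3s_j$, so that $l\le k+1$. Therefore
\begin{equation}\label{rest}
|R|\le e_{k+1}+\sum_{l\le j\le k}3s_j\le8s_k\le4s_{-m}+8\sum_js_j\kappa(e_j/s_j).
\end{equation}
We also have
\begin{equation}\label{incr}
\Delta_j^2\chi_j\le9s_j^2\bigl(\kappa(e_j/s_j)+\kappa(e_{j+1}/s_{j+1})\bigr).
\end{equation}
This is clear if one of the two ratios exceeds $1$. Otherwise it follows from $|\Delta_j|\le e_j+e_{j+1}$ and the Cauchy--Schwarz inequality.

Define arrays $h^j$ and $r^0$ by integrating $\Delta_j\chi_j/(3s_j)$ and $R$ over $x'$ with respect to $P_n$. Since $\Delta_j\chi_j$ is antisymmetric in $(x,x')$, the array $h^j$ is centred. It satisfies $\|h^j\|_\infty\le1$, and it is a function of $G_j=(\xi^j,\dots,\xi^m)$. By (\ref{incr}), $\E\sigma^2(h^j)\le d_j+d_{j+1}$. Set
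$$ \eta=\sum_{j<m}3s_j\,\E(h^j\mid\xi),\qquad r=\E(r^0\mid\xi). $$
Then (\ref{chain}) gives $\xi=\E\xi+\eta+r$. Part~1 follows from (\ref{rest}) and (\ref{budget}).

For part~2, take the $\xi^j$ conditionally independent of $Y$ given $\xi$. Then
$$ I(Y;G_j)\le I(\xi;G_j)\le\sum_{k\ge j}H_k . $$
Apply (\ref{gibbs}) to the conditional law of $Y$ given $G_j$, and use the Bernstein condition for $\pm h^j$. We obtain
$$ \bigl|\E\bigl(h^j(Y)-h^j(Y')\bigr)\bigr|\le\sum_{k\ge j}H_k+K(d_j+d_{j+1}). $$
Multiply by $3s_j$, sum over $j$, and use (\ref{budget}).

For part~3, extend a coupling of $X$ with $r$ to a coupling of $X$ with $\xi$, and write $r=\xi-\E\xi-\eta$. The term $\xi$ contributes at most $W(\xi)$. The deterministic array $\E\xi$ contributes nothing. The term $\eta$ contributes at most $c\lambda$, by part~2 with $Y=X$. \qed

\section{The positive part}
\label{Pos}

\begin{thm}
\label{pos}
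If $Y$ is $K$-spread, and $r$ is a random array coupled with $Y$ in any way, then
$$ \E\bigl(r(Y)-r(Y')\bigr)\le4K\,W(r)+13K\,\E\|r\|_1 . $$
\end{thm}

For a nonnegative random array $a$, let $V(a)$ be the maximum of $\E a(X)$ over all couplings. Write $r^+$ for the array $(\max\{r_n,0\})$. The first lemma replaces the contraction principle, which is usually stated for symmetric sums.

\begin{lemma}
\label{contract}
$V(r^+)\le2W(r)+6\,\E\|r\|_1$.
\end{lemma}

\Proof Start with a coupling of $r$ and $X$ that attains $V(r^+)$. We replace $X_1,\dots,X_N$ in turn by new variables $\hat X_1,\dots,\hat X_N$, keeping the law $P$ at every step.

At step $n$ toss an independent fair coin. Let $E_n$ be the event that it shows heads and $r_n(X_n)>0$. On $E_n$ put $\hat X_n=X_n$. Off $E_n$, draw $\hat X_n$ afresh from the conditional law of $X_n$, given the complement of $E_n$ and the other $N-1$ current coordinates. This does not change the joint law of the $N$ coordinates.

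Given the other coordinates, $X_n$ has law $P_n$ and the complement of $E_n$ has probability at least $1/2$. So the law from which we draw has density at most $2$ with respect to $P_n$. Hence
$$ \E r_n(\hat X_n)\ge\tfrac12\E r_n^+(X_n)-2\,\E\int|r_n|\,dP_n . $$
Now sum over $n$, and use $\E r(\hat X)\le W(r)+\E\|r\|_1$. \qed

The second lemma is a version, for general product spaces, of the fractional form of the theorem of Park and Pham (2024). The kernel and the use of the law of large numbers are taken from Li (2026), who worked with random subsets.

\begin{lemma}
\label{cover}
If $Y$ is $K$-spread and $a$ is a nonnegative random array, then $\E a(Y)\le2K\,V(a)$ for every coupling of $a$ with $Y$.
\end{lemma}

\Proof Let $\Lambda$ contain each index with probability $1/K$, independently of everything else. Then for all $\Gamma$ and $y$,
\begin{equation}\label{thin}
\Pr(\Gamma\subseteq\Lambda,\ Y_n=y_n\text{ for }n\in\Gamma)\le\prod_{n\in\Gamma}P_n(y_n).
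\end{equation}
Say that $\cA\subseteq\Omega$ {\em covers\/} $(\Lambda,y)$ if there are $x,x'\in\cA$ with $y_n\in\{x_n,x_n'\}$ for all $n\in\Lambda$. We claim that if $\alpha=P(\cA)>0$, then
\begin{equation}\label{uncovered}
\Pr\bigl(\cA\text{ does not cover }(\Lambda,Y)\bigr)\le(1-\alpha)/\alpha .
\end{equation}

Let $g=1_\cA$ and $k_n(x)=1\{x=y_n\}/P_n(y_n)-1$. The numbers $g_\Gamma(y)=\E\,g(X)\prod_{n\in\Gamma}k_n(X_n)$ are the values at $y$ of the components of the Hoeffding decomposition of $g$. Thus $g_\emptyset=\alpha$ and $\sum_{\Gamma\ne\emptyset}\int g_\Gamma^2\,dP=\alpha(1-\alpha)$.

The kernel $1-k_n(x)k_n(x')$ vanishes when neither $x$ nor $x'$ equals $y_n$. So if a fixed pair $(\Lambda,y)$ is not covered, then
$$ 0=\E\,g(X)g(X')\prod_{n\in\Lambda}\bigl(1-k_n(X_n)k_n(X_n')\bigr)=\sum_{\Gamma\subseteq\Lambda}(-1)^{|\Gamma|}g_\Gamma(y)^2 . $$
Hence $\alpha^2\le\sum_{\emptyset\ne\Gamma\subseteq\Lambda}g_\Gamma(y)^2$. By (\ref{thin}), this sum has mean at most $\alpha(1-\alpha)$ when evaluated at the random pair $(\Lambda,Y)$. This proves (\ref{uncovered}).

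By (\ref{transport}) there is $\gamma$ with $\E\gamma(a)=0$ such that $u(x)=\max_b(b(x)-\gamma(b))$ has $\E u(X)=V(a)$. Take $L$ independent copies $(\Lambda^l,Y^l,a^l)$. Inequality (\ref{thin}) persists in the product space $\Omega^L$. For $\epsilon>0$ let
$$ \cA=\Bigl\{(x^1,\dots,x^L):\ \sum_lu(x^l)\le L(V(a)+\epsilon)\Bigr\}. $$
The measure of $\cA$ tends to $1$ as $L\to\infty$. So by (\ref{uncovered}), with probability tending to $1$ the copies are covered by two points $(x^l)$ and $(x'^l)$ of $\cA$. When this happens, since $a^l\ge0$,
$$ \sum_l\Bigl(\sum_{n\in\Lambda^l}a^l_n(Y^l_n)-2\gamma(a^l)\Bigr)\le\sum_l\bigl(u(x^l)+u(x'^l)\bigr)\le2L(V(a)+\epsilon). $$
The left side, divided by $L$, tends in probability to $\E a(Y)/K$. \qed

\Proofof{Theorem~\ref{pos}} The two lemmas give
$$ \E r(Y)\le\E r^+(Y)\le4K\,W(r)+12K\,\E\|r\|_1 . $$
The law of $Y_n'$ is at most $KP_n$, so $-\E r(Y')\le K\,\E\|r\|_1$. \qed

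\section{A comparison principle}
\label{Comp}

Given maps $\phi_n$ from $\Omega_n$ to a normed space, write $S=\sum_n\phi_n(X_n)$ and $S_Y=\sum_n\phi_n(Y_n)$.

\begin{thm}
\label{comp}
If $Y$ is $K$-Bernstein and $K$-spread, then for every continuous convex function $\Phi$,
$$ \E\Phi\Bigl(\frac{S_Y-\E S_Y}{cK}\Bigr)\le\E\Phi(S-\E S). $$
\end{thm}

\Proof Let $\xi$ be any random array coupled with $Y$. We claim that
\begin{equation}\label{linear}
\E\bigl(\xi(Y)-\xi(Y')\bigr)\le cK\,W(\xi).
\end{equation}
Adding constants to the functions $\xi_n$ changes neither side, so we may suppose that $\xi$ is centred. Split it by Theorem~\ref{split}. The array $\E\xi$ contributes nothing, part~2 bounds the contribution of $\eta$, and Theorem~\ref{pos} with parts~1 and~3 bounds that of $r$. Letting $\lambda$ decrease to $W(\xi)$ gives (\ref{linear}).

Let $c$ be the constant in (\ref{linear}). Choose, as a function of $Y$, a subgradient $x^*$ of $\Phi$ at the point $(S_Y-\E S_Y)/(cK)$. Put $\xi_n=x^*\circ\phi_n$, and let $\Phi^*$ be the convex conjugate of $\Phi$. Then
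$$ \E\Phi\Bigl(\frac{S_Y-\E S_Y}{cK}\Bigr)=\frac{\E(\xi(Y)-\xi(Y'))}{cK}-\E\Phi^*(x^*)\le W(\xi)-\E\Phi^*(x^*). $$
Under a coupling of $x^*$ and $X$ that attains $W(\xi)$, the right side equals $\E\bigl(x^*(S-\E S)-\Phi^*(x^*)\bigr)$. By Young's inequality this is at most $\E\Phi(S-\E S)$. \qed

\section{Tail distributions}
\label{Tail}

From now on $X_1,\dots,X_N$ are independent Borel random vectors in a separable Banach space $\cX$, each $\Omega_n$ is $\cX$, and $S=\sum_nX_n$. Constants may depend upon $A$, but upon nothing else; for $A=2$ they are universal. Define
$$ f(t)=\price\{x\in\cX^N:|x_1+\dots+x_N|>t\},\qquad F(\theta)=\inf\{t\ge0:f(t)\le\theta\}. $$

\begin{thm}
\label{tail}
For all $t>0$,
$$ c^{-1}f(ct)\le\Pr(|S|>t)\le f(t). $$
Consequently $S^*(\theta)\le F(\theta)\le c\,S^*(\theta/c)$ for $0<\theta<1$.
\end{thm}

There is a one sided companion. By a {\em gauge\/} we mean the Minkowski functional of a convex neighbourhood of the origin, which need be neither symmetric nor bounded. In the next theorem $f$, $F$, $S^*$ and $S^{**}$ are all formed with a gauge in place of the norm.

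\begin{thm}
\label{gauge}
Suppose that the $X_n$ are integrable and that $\E S=0$. For every gauge and every $0<\theta\le1/2$,
$$ S^*(\theta)\le F(\theta)\le c\,S^{**}(\theta). $$
\end{thm}

Two examples show what the two kinds of witness are doing. First, let $X_n=\varepsilon_nv_n$ with $v_n\ne0$, and take $A=2$. Let $Y$ be any random vector of signs with $\E e^{\langle h,Y\rangle}\le e^{2\sum h_n^2}$ for all $h\in\R^N$. Every witness, evaluated at $(Y_nv_n)$, has mean at most its price. So Theorem~\ref{tail} gives
$$ \Pr\Bigl(\Bigl|\sum Y_nv_n\Bigr|>ct\Bigr)\le c\Pr\Bigl(\Bigl|\sum\varepsilon_nv_n\Bigr|>t\Bigr). $$
This is a comparison form of the theorem of Bednorz and Lata{\l}a.

Second, give $\R^N$ the norm equal to the sum of the $k$ largest absolute values of the coordinates. Let $X_n$ be the $n$th unit vector with probability $1/N$, and $0$ otherwise. Then $\E|S|\le1$, all $|X_n|\le1$, and $\E|x^*(S)|\le k/N$ for every functional $x^*$ of norm one. Nevertheless $\Pr(|S|>k-1)$ has a limit of at least $1/(e\,k!)$ as $N\to\infty$. So this tail is not accounted for by the mean, the largest summand and the individual functionals. The $\binom Nk$ boxes that make $k$ summands nonzero do account for it, and give $f(k-1)\le A^k/k!$.

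For the proofs we return to the finite model.

\begin{lemma}
\label{mix}
Let $E\subseteq\Omega$ and $0<\theta\le\price(E)$. There is a probability measure $\nu$ on $E$ such that a point $Y$ with law $\theta\nu+(1-\theta)P$ is $K$-Bernstein and $K$-spread, where $K$ depends only upon $A$.
\end{lemma}

\Proof Consider a finite family of witnesses that contains the constant $1$. Linear programming duality gives a measure $m$ on $E$, of mass at least $\price(E)$, with $\int w\,dm\le\price(w)$ for every $w$ in the family. Its mass is at most $1$. By compactness there is one such $m$ for all witnesses at once. Let $\nu$ be its normalization. Then $\E w(Y)\le2\price(w)$ for every witness $w$. In particular $Y$ is $2A$-spread.

Let $h$ be centred with $\|h\|_\infty\le1$, and write $\sigma=\sigma(h)$. By Jensen's inequality,
$$ \E e^{h(Y)-\E h(Y)}\le\E e^{h(Y)}\,\E e^{-h(Y)}\le\bigl(\E\cosh h(Y)\bigr)^2 . $$
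So it suffices to show that $\E\cosh h(Y)\le e^{c\sigma^2}$. We know that $\E\cosh h(Y)\le2e^{A\sigma^2}$, and this is enough if $\sigma\ge1/6$.

Suppose then that $0<\sigma<1/6$. Let $b_n=h_n1\{|h_n|>\sigma\}$, so that $\|b\|_1\le\sigma$. Let $a$ be the array $h-b$ with each coordinate centred. Then $\|a\|_\infty\le2\sigma$ and $\sigma(a)\le\sigma$, and
$$ |h(Y)|\le|a(Y)|+R+\sigma,\qquad R=\sum_n|b_n(Y_n)| . $$
The function $\psi=\cosh-1$ is even and convex, and $\psi(\delta u)\le\delta^2\psi(u)$ for $0\le\delta\le1$. Thus
$$ 3\,\E\psi(h(Y))\le\E\psi(3a(Y))+\E\psi(3R)+\psi(3\sigma). $$
The last term is at most $c\sigma^2$. The first is at most $36\sigma^2\,\E\cosh(a(Y)/(2\sigma))\le72e^{A/4}\sigma^2$.

For the middle term put $u_n=e^{3|b_n|}-1$. We have $u_n\le20|b_n|$ and $u_n-3|b_n|\le17b_n^2$, and
$$ \psi(3R)\le e^{3R}-1-3R=\sum_n\bigl(u_n-3|b_n|\bigr)(Y_n)+\sum_{|\Lambda|\ge2}\ \prod_{n\in\Lambda}u_n(Y_n). $$
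Since $Y$ is $2A$-spread, the mean of this is at most $34A\sigma^2+(e^{40A\sigma}-1-40A\sigma)\le c\sigma^2$. \qed

\begin{prop}
\label{finite}
In the finite model, let $S=\sum_n\phi_n(X_n)$ have mean zero, and let $|\cdot|$ be a gauge. If $0<\theta\le1/2$ and $t\ge c\,S^{**}(\theta)$, then $\price\{|S|>t\}<\theta$.
\end{prop}

\Proof Suppose that the price is at least $\theta$, and take $\nu$, $Y$ and $K$ from Lemma~\ref{mix}. Regard $S$ as a function on $\Omega$, and let $z=\E S_Y=\theta\int S\,d\nu$. Then $\int(S-z)\,d\nu=(1-\theta)z/\theta$, and so $|z|\le\int|S-z|\,d\nu$. As $\nu$ lives on $\{|S|>t\}$,
$$ t<\int|S|\,d\nu\le2\int|S-z|\,d\nu . $$
The law of $Y$ is at least $\theta\nu$. Let $c_0$ be the constant $cK$ of Theorem~\ref{comp}, and apply that theorem with $\Phi=(|\cdot|-u)_+$. For every $u\ge0$ we get
$$ \int|S-z|\,d\nu\le c_0u+\frac1\theta\,\E(|S_Y-z|-c_0u)_+\le c_0\Bigl(u+\frac1\theta\,\E(|S|-u)_+\Bigr). $$
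By (\ref{shortfall}), $t<2c_0S^{**}(\theta)$. \qed

To pass to general laws, suppose that $\phi_n:\cX\to\cX$ are Borel maps with finitely many values. Their level sets of positive probability form a finite model. A witness for this model gives a witness on $\cX^N$ of the same price, if we put $h_n=0$ on the level sets of probability zero. Those level sets are themselves covered by boxes of price zero. So Proposition~\ref{finite} applies to $\sum_n\phi_n(X_n)$, after subtracting its mean.

\Proofof{Theorem~\ref{tail}} The upper bound for the tail is (\ref{markov}). Since $f\le1$, for the lower bound it suffices to prove that $f(ct)\le c\theta$ whenever $\Pr(|S|>t)<\theta\le1/160$.

We use two classical inequalities for a sum $D$ of independent symmetric vectors $D_n$; see Ledoux and Talagrand (1991, Propositions 2.3 and 6.7). L\'evy's inequality is
$$ \Pr(\max_n|D_n|>u)\le2\Pr(|D|>u). $$
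Hoffmann-J{\o}rgensen's inequality says that if all $|D_n|\le v$, then
$$ \Pr(|D|>2u+v)\le4\Pr(|D|>u)^2 . $$

We have $\Pr(|S-S'|>2t)\le2\theta$. So L\'evy's inequality and independence give
$$ \sum_n\Pr(|X_n-X_n'|>2t)\le-\log(1-4\theta)\le8\theta . $$
By Fubini's theorem and tightness there are points $z_n$, and compact sets $C_n$ within distance $2t$ of $z_n$, such that $\sum_n\Pr(X_n\notin C_n)\le9\theta$. Choose $\phi_n$ with finitely many values, so that $\phi_n(x)\in C_n$ and $|\phi_n(x)-x|\le t/N$ for $x\in C_n$, and $\phi_n(x)=z_n$ for $x\notin C_n$. Then $T=\sum_n\phi_n(X_n)$ satisfies $\Pr(|T|>2t)\le10\theta$.

The vector $D=T-T'$ is a sum of independent symmetric vectors bounded by $4t$. Put $u_k=(2^{k+3}-4)t$ and $p_k=\Pr(|D|>u_k)$. Then $p_0\le20\theta$ and $p_{k+1}\le4p_k^2$, whence $p_k\le20\theta\,2^{1-2^k}$. By Jensen's inequality,
$$ \E(|T-\E T|-4t)_+\le\E(|D|-4t)_+\le\sum_{k\ge0}2^{k+3}t\,p_k\le c\,t\theta . $$
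Thus $(T-\E T)^{**}(\theta)\le ct$ and $\E|T-\E T|\le ct$. Since $\Pr(|T|\le2t)\ge1/2$, also $|\E T|\le ct$.

By Proposition~\ref{finite} there is a constant $c_1$ such that the set
$$ E=\Bigl\{x:\Bigl|\sum_n\phi_n(x_n)-\E T\Bigr|>c_1t\Bigr\} $$
has price at most $\theta$. If $x\notin E$ and $x_n\in C_n$ for all $n$, then $|\sum_nx_n|\le t+|\E T|+c_1t\le c_2t$. The boxes $\{x_n\notin C_n\}$ have total price at most $9A\theta$. Therefore $f(c_2t)\le(9A+1)\theta$. The statement about $F$ follows by taking inverses. \qed

\Proofof{Theorem~\ref{gauge}} The first inequality follows from (\ref{markov}). For the second, write $\|\cdot\|$ for the norm of $\cX$, and note that the gauge is Lipschitz for this norm. Given $\epsilon>0$, choose compact sets $C_n$ with $\E(1+\|X_n\|)1_{X_n\notin C_n}\le\epsilon$. Choose $\phi_n$ with finitely many values, within $\epsilon$ of the identity on $C_n$, and zero elsewhere. Then $T=\sum_n\phi_n(X_n)$ has $\E\|T-S\|\le2N\epsilon$. So as $\epsilon\to0$, we have $\E T\to0$ and $(T-\E T)^{**}(\theta)\to S^{**}(\theta)$.

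Let $t>c\,S^{**}(\theta)$, with $c$ as in Proposition~\ref{finite}. For small $\epsilon$, that proposition and the boxes $\{x_n\notin C_n\}$ give $f(t)\le\theta+AN\epsilon$. Hence $f(t)\le\theta$. \qed

\section{$L_p$ norms and rearrangement invariant spaces}
\label{Lp}

Theorem~\ref{tail} determines the decreasing rearrangement of $S$ up to a dilation, and with it the other usual measures of size. We regard $F$ as a random variable on $(0,1)$.

\begin{cor}
For every $p>0$,
$$ \|S\|_p\le\Bigl(p\int_0^\infty t^{p-1}f(t)\,dt\Bigr)^{1/p}\le c^{1+1/p}\|S\|_p . $$
If $\cL$ is a quasi-normed rearrangement invariant space, then $\|S\|_\cL\le\|F\|_\cL\le c_\cL\|S\|_\cL$. Here $c_\cL$ depends only upon $A$ and the constant in the quasi-triangle inequality of $\cL$.
\end{cor}

\Proof For the first statement, integrate Theorem~\ref{tail}. For the second, use $S^*(\theta)\le F(\theta)\le cS^*(\theta/c)$. The function $\theta\mapsto Z^*(\theta/2)$ is a sum of two disjoint functions whose rearrangements are at most $Z^*$. So each halving of the argument multiplies the quasi-norm by at most twice the quasi-triangle constant. \qed

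Thus the constants for $L_p$ are uniform over $p\ge p_0>0$, and $\cL$ need not lie between two $L_p$ spaces. For a gauge and a mean zero sum, Theorem~\ref{gauge} and Hardy's inequality give $\|S\|_p\le\|F\|_p\le c\|S\|_p$ for all $p\ge2$.

The maximal function $U=\max_k|X_1+\dots+X_k|$ is also covered. It is the norm, in $\ell_\infty^N(\cX)$, of the sum of the independent vectors $(0,\dots,0,X_n,\dots,X_n)$, in which $X_n$ occupies the places from $n$ to $N$. This leads to our last result, a Banach space counterpart of Nagaev's (1972) criterion for the strong law.

\begin{cor}
Let $(X_n)_{n\ge1}$ be any independent random vectors in a separable Banach space. Let $f_k$ be the function $f$ associated with the maximal function $U_k$ of the block $(X_n)_{2^{k-1}<n\le2^k}$. Then $n^{-1}(X_1+\dots+X_n)\to0$ almost surely if and only if $\sum_kf_k(\epsilon2^k)<\infty$ for every $\epsilon>0$.
\end{cor}

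\Proof By the triangle inequality, the strong law holds if and only if $2^{-k}U_k\to0$ almost surely. The $U_k$ are independent, so by the Borel--Cantelli lemmas this means that $\sum_k\Pr(U_k>\epsilon2^k)<\infty$ for every $\epsilon>0$. Now apply Theorem~\ref{tail}. \qed

\section*{References}

\begin{list}{}{\leftmargin=2em \itemindent=-2em \itemsep=0pt}
\item Bednorz, W. and Lata{\l}a, R. (2014). On the boundedness of Bernoulli processes. {\em Ann. of Math.} {\bf 180}.
\item Bednorz, W. and Martynek, R. (2022). The suprema of infinitely divisible processes. {\em Ann. Probab.} {\bf 50}.
\item Bednorz, W., Martynek, R. and Meller, R. (2024). Small cover approach to the suprema of positive canonical processes. arXiv:2401.14045.
\item Hahn, M. and Klass, M. (1997). Approximation of partial sums of arbitrary i.i.d.\ random variables and the precision of the usual exponential upper bound. {\em Ann. Probab.} {\bf 25}.
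\item Hitczenko, P. and Montgomery-Smith, S. (2001). Measuring the magnitude of sums of independent random variables. {\em Ann. Probab.} {\bf 29}.
\item Hu, X. and Wang, H. (2026). Failure of convex-hull bounds under log-convex tails. arXiv:2607.00538.
\item Hu, X., Wang, H. and Wu, X. (2026). Majorizing measures for canonical processes with log-concave tails. arXiv:2609.13959. See also arXiv:2609.24301.
\item Klass, M. and Nowicki, K. (2010). Uniformly accurate quantile bounds for sums of arbitrary independent random variables. {\em J. Theoret. Probab.} {\bf 23}.
\item Lata{\l}a, R. (1997). Estimation of moments of sums of independent real random variables. {\em Ann. Probab.} {\bf 25}.
\item Ledoux, M. and Talagrand, M. (1991). {\em Probability in Banach Spaces.} Springer.
\item Li, C. (2026). On $p$-spread measures. arXiv:2609.08967.
\item Liu, J. and Zadik, I. (2026). A Bayesian proof of the Bernoulli theorem. arXiv:2608.11031.
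\item Nagaev, S. V. (1972). On necessary and sufficient conditions for the strong law of large numbers. {\em Theory Probab. Appl.} {\bf 17}.
\item Park, J. and Pham, H. T. (2024). On a conjecture of Talagrand on selector processes and a consequence on positive empirical processes. {\em Ann. of Math.} {\bf 199}.
\item Talagrand, M. (1987). Regularity of Gaussian processes. {\em Acta Math.} {\bf 159}.
\item Talagrand, M. (2010). Are many small sets explicitly small? {\em Proc. 42nd ACM Symposium on Theory of Computing.}
\item Talagrand, M. (2021). {\em Upper and Lower Bounds for Stochastic Processes}, 2nd ed. Springer.
\item van Handel, R. (2025). On the subgaussian comparison theorem. Preprint.
\end{list}

\end{document}
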